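\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\CFa}{\widehat{\mathit{CF}}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\CFDA}{\widehat{\mathit{CFDA}}}
\newcommand{\CFDD}{\widehat{\mathit{CFDD}}}
\newcommand{\Alg}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\Id}{\mathbb I}
\newcommand{\AZ}{\mathsf{AZ}}
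\newcommand{\spinc}{\mathfrak s}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Bypass maps and Pin(2)-equivariant Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a homotopy coherent action of $\Pin$ on the Heegaard Floer complex $\CFa$ of a spin rational homology sphere, refining the involution of Hendricks and Manolescu. The action comes from bordered Floer homology: two bypass maps from the identity bimodule to the boundary Dehn twist generate a circle action, and conjugation exchanges them. We prove a localization theorem for this action and use it to define homology cobordism invariants $\alpha\geq\beta\geq\gamma$ lifting the Rokhlin invariant. In particular, we obtain a proof without gauge theory of Manolescu's theorem that the triangulation conjecture is false.
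\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}
This paper builds a $\Pin$ symmetry of the Heegaard Floer complex out of the bimodules of bordered Floer homology. We first explain why such a symmetry is wanted.

Bordered Floer homology \cite{LOT18,LOT15} assigns algebras to surfaces and bimodules to three-dimensional cobordisms. It computes $\HFa$, the specialization $U=0$ of Heegaard Floer homology, whereas most applications to four-manifolds and to homology cobordism need the variable $U$. Lipshitz, Ozsv\'ath, and Thurston developed weighted $A_\infty$-algebras and their tensor products in order to restore $U$ as a deformation parameter \cite{LOT20}. They have constructed the resulting algebra and modules for torus boundary \cite{LOT21,LOT23}.

In Seiberg-Witten theory, $U$ has a different origin. It is the equivariant parameter of a circle action, which for a spin structure extends to $\Pin=S^1\cup jS^1$. Manolescu used the larger group to disprove the triangulation conjecture \cite{Man16}; see also \cite{Lin18}. On the Heegaard Floer side, Hendricks and Manolescu constructed the action of $j$, as a map $\iota$ defined up to homotopy \cite{HM17}. They pointed out that a full $\Pin$ theory appears to require naturality to infinite order. The correction terms defined using $\iota$ alone do not lift the Rokhlin invariant.

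We show that the whole group acts, and that the undeformed bordered algebras already determine the action. Conjugation is a bimodule $J$ whose square $T$ is the boundary Dehn twist. Bypass attachment gives a map $\eta\colon\Id\to T$, and conjugating by $J$ gives a second map $\eta'$. Both are invertible on the invariants of three-manifolds. We think of them as the two half-circles from $1$ to $j^2=-1$ in $\Pin$. All the higher homotopies then exist and are unique, because the relevant negative Ext groups vanish. No higher naturality is needed.

\subsection{Statement of results}
Let $\FF=\FF_2$. An \emph{action} of a topological group $G$ on a chain complex $C$ means a homotopy coherent action, that is, a local system on $BG$ with fiber $C$. Write $H_G(C)=H^*(BG;C)$. This is a module over
\[
H^*(BS^1)=\FF[U]\qquad\text{or}\qquad H^*(B\Pin)=\FF[Q,V]/(Q^3),
\]
where $Q$, $U$, and $V$ lower the Maslov grading by $1$, $2$, and $4$.

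\begin{theorem}\label{thm:action}
Let $Y$ be a rational homology sphere and $\spinc$ a spin$^c$ structure. There is an action of $S^1$ on $\CFa(Y,\spinc)$, which extends to $\Pin$ if $\spinc$ is a spin structure. The resulting equivariant complex $C(Y,\spinc)$ has the following properties:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A:inv} Up to equivariant quasi-isomorphism, it depends only on $(Y,\spinc)$.
\item\label{A:iota} The element $j$ acts on $\HFa(Y,\spinc)$ by the Hendricks-Manolescu involution $\iota$.
\item\label{A:dual} If $Y$ is an integer homology sphere, then $C(-Y)$ is $\Pin$-equivariantly dual to $C(Y)$.
\item\label{A:ribbon} If there is a homology cobordism without $3$-handles from an integer homology sphere $Y$ to $Y'$, then $C(Y)$ is a graded, $\Pin$-equivariant retract of $C(Y')$.
\end{enumerate}
\end{theorem}

The action is far from trivial. It obeys the same localization theorem as the action on the Seiberg-Witten Floer spectrum.

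\begin{theorem}\label{thm:local}
For every rational homology sphere $(Y,\spinc)$, the module $U^{-1}H_{S^1}(C(Y,\spinc))$ is free of rank one over $\FF[U^{\pm1}]$. If $(Y,\spinc)$ is the spin boundary of $X$, then $V^{-1}H_{\Pin}(C(Y,\spinc))$ is free of rank one over $\FF[Q,V^{\pm1}]/(Q^3)$, with a generator in Maslov grading $-\sigma(X)/4$.
\end{theorem}

Following Manolescu's recipe, we extract three numbers from this module (Definition~\ref{def:abc}).

\begin{theorem}\label{thm:abc}
The complex $C(Y)$ of an integer homology sphere determines integers $\alpha(Y)\geq\beta(Y)\geq\gamma(Y)$ with the following properties:
\begin{enumerate}[label=(H\arabic*)]
\item They are invariants of homology cobordism.
\item $\beta(-Y)=-\beta(Y)$ and $\gamma(-Y)=-\alpha(Y)$.
\item Each of them reduces modulo $2$ to the Rokhlin invariant $\mu(Y)$.
\end{enumerate}
\end{theorem}

If $Y$ is homology cobordant to $-Y$, then $\beta(Y)=0$, and so $\mu(Y)=0$. By work of Galewski-Stern and Matumoto \cite{GS80,Mat78}, this gives a Heegaard Floer proof of the following.

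\begin{corollary}[Manolescu \cite{Man16}]
In every dimension $n\geq5$ there is a closed topological manifold with no simplicial triangulation.
\end{corollary}

These results come from an action on the categories associated to surfaces. In Section~\ref{sec:lifts} we attach to the genus $g$ surface the derived category $\cD_g$ of graded modules over its bordered algebra. To a cobordism $Y$ with $H_2(Y)=0$ we attach a family of functors, the \emph{lifts} of its bimodule.

\begin{theorem}\label{thm:bordered}
There are full subcategories $\cD_g^\flat\subset\cD_g$ with actions of $S^1$, so that:
\begin{enumerate}[label=(B\arabic*)]
\item\label{B:pin} Each lift $J$ of conjugation with $J^2\cong T$ extends the action to $\Pin$.
\item\label{B:comp} Each lift of a compression body is $S^1$-equivariant in a way that is unique up to contractible choice. The same holds for $\Pin$ if the lift intertwines the chosen functors $J$.
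\item\label{B:pair} The lifts of any cobordism are $S^1$-equivariant, and the invariance and pairing theorems hold equivariantly.
\end{enumerate}
\end{theorem}

\subsection{Earlier work and remaining questions}
The closest earlier work is by Hendricks and Lipshitz \cite{HL19}. They computed $\iota$ using the bimodule $J$, together with the rigidity of the invariants of handlebodies and mapping classes. Our arguments take that idea to all orders. The identification of the boundary twist with the Serre functor is from \cite{LOT11}, and the bordered form of Honda's bypass triangle is from \cite{EVZ17}. Pairs of natural transformations between the Serre functor and the identity appear in Seidel's noncommutative pencils \cite{Sei17}. The relation between circle actions on categories and curved deformations is emphasized by Teleman \cite{Tel14}. A link between rotation at the basepoint and the variable $U$ was found by Hendricks, Hom, Stoffregen, and Zemke \cite{HHSZ22}.

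We expect that $H_{S^1}(C(Y,\spinc))\cong\mathit{HF}^-(Y,\spinc)$, and that $\alpha$, $\beta$, $\gamma$ agree with Manolescu's invariants. We do not prove either statement, and neither is used below. Proposition~\ref{prop:triangle} is the first case of the comparison with $\mathit{HF}^-$: it says that a triangle in the torus covering the basepoint once contributes $U$.

\begin{remark}
Heuristically, the circle action takes the place of a weighted deformation. It is generated by an automorphism $u$ of the identity functor, and $w=1+u$ plays the role of the curvature. The diagonal action on a tensor product has $w=w_1+w_2+w_1w_2$, which is the form of the maximal seed of \cite{LOT20}.
\end{remark}

\section{Bordered invariants and their lifts}\label{sec:lifts}

\begin{convention}
Degrees are cohomological, so the degree is minus the Maslov grading. Categories are $\FF$-linear stable $\infty$-categories, and functors between derived categories are given by bimodules. We write $\Hom$ for the morphism complex and $\Hom^k$ for its cohomology. Thus $\pi_k$ of a mapping space is $\Hom^{-k}$. The linear dual of $C$ is $C^*$.
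\end{convention}

\subsection{Lifts}
Let $F_g$ be the surface of the split pointed matched circle of genus $g$, and let $\Alg_g$ be the middle summand of its algebra. The algebra is graded by a central extension $G_g$ of $H_1(F_g)$ by $\ZZ=\langle\lambda\rangle$ \cite{LOT18}. Let $\cD_g$ be the derived category of $G_g$-graded modules, with shift given by $\lambda$. In particular, $\cD_0$ is the category of chain complexes. The group $G_g$ acts on $\cD_g$ by regrading, and we call these functors \emph{translations}. Up to shift, they are indexed by $H_1(F_g)$.

A \emph{cobordism} from $F_g$ to $F_h$ is an arced cobordism in the sense of \cite{LOT15}, with a neighborhood of the arc removed. Its boundary consists of two punctured surfaces and an annulus. Two sutures run across the annulus, making it a bordered sutured manifold \cite{Zar09}. Bordered manifolds with connected boundary are the cases $g=0$ and $h=0$. We always assume that $H_2(Y)=0$ for a cobordism $Y$.

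The bimodule $\CFDA(Y)$ is graded by a set with commuting actions of $G_h$ and $G_g$, on which $\lambda$ acts freely. Choose an element $s$ of this set, and pull the bimodule back along the orbit map $(a,b)\mapsto asb$. The result defines a functor $\cD_g\to\cD_h$, which we call a \emph{lift} of $Y$. We use the same term for other dividing sets on the annulus.

A composition of lifts is a pullback of the box tensor product, with coefficients twisted by the common stabilizer of the two chosen elements. That stabilizer is $H_2$ of the union. So the graded invariance and pairing theorems \cite{LOT15,Zar09} say the following. The collection of lifts is an invariant of $Y$, and if $H_2(Y'\cup Y)=0$ then the lifts of $Y'\cup Y$ are the compositions of lifts of $Y'$ and $Y$.

A \emph{compression body} is a cobordism obtained from a mapping cylinder by attaching only $1$-handles or only $2$-handles. Up to shift, the lifts of a compression body $Y$ form a torsor over $H_1(Y)$, acting by translations. A \emph{handlebody object} is a lift $M\in\cD_g$ of a handlebody. Lifts of a handlebody that differ by a nonzero homology class have no morphisms between them, as one sees for the standard handlebody. By composing with handlebodies, it follows that such lifts of any compression body are not isomorphic.

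Suppose that $M$ is a lift of a type $D$ structure. Let $\pair{M}{X}$ be the tensor product of the dual type $D$ structure with $X$. This is the complex of morphisms from $M$ to $X$ with finite support, and $\pair{M}{-}$ is a lift of the mirror manifold \cite{LOT11}. If $Y=-H_0\cup H_1$ is a Heegaard splitting of a rational homology sphere and $M_i$ is a lift of $H_i$, then
\[
\pair{M_0}{M_1}=\Hom(M_0,M_1)\simeq\CFa(Y,\spinc)
\]
up to shift. Here $H_1(F_g)$ acts freely on the set of pairs $(M_0,M_1)$ up to shifts, and the quotient is the set of spin$^c$ structures.

\begin{lemma}\label{lem:handles}
Let $S$ and $S'$ be lifts of compression bodies with $n$ $1$-handles and with $2$-handles, respectively. Then composition gives quasi-isomorphisms
\[
\Hom(X,X')\simeq\Hom(SX,SX'),\qquad \Hom(X,X')\simeq\Hom(XS',X'S')
\]
for all composable functors $X,X'$. Also, $\pair{SM}{S-}\cong\pair{M}{-}[-n]$ for any handlebody object $M$.
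\end{lemma}
\begin{proof}
Mapping cylinders give equivalences, so it suffices to treat one standard handle. Consider the idempotents of $\Alg_{g+1}$ with $g$ strands in the first summand of the matched circle and one strand in the second. Strands only move upward, so the subalgebra they cut out is $\Alg_g\otimes\Alg_1$. Induction from this subalgebra is therefore fully faithful.

By \cite[Section 8]{LOT14}, $S$ is the induction of $X\otimes N$, where $N$ is a lift of a solid torus. It has generators $n_i$, $i\in\ZZ$, with $\delta^1(n_i)=\rho_{12}\otimes n_{i+1}$. So $\Hom(SX,SX')$ is the fiber of $1+\mathrm{shift}$ acting on $\prod_{\ZZ}\Hom(X,X')$, which is $\Hom(X,X')$. With finite supports the product becomes a sum, and the fiber is one copy shifted by $[-1]$. For $S'$, convert to type $\mathit{DD}$ bimodules and exchange the two boundary components.
\end{proof}

In particular, a handlebody object has $\Hom(M,M)\simeq\FF$ and $\pair{M}{M}\simeq\FF[-g]$.

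\subsection{The Serre functor and conjugation}
Let $\nu$ be the functor given by the bimodule $\Alg_g^*$. For any type $D$ structure $M$ with finitely many generators in each class of $H_1(F_g)$, composition followed by a trace gives
\begin{equation}\label{eq:serre}
\Hom(X,\nu M)\cong\pair{M}{X}^*.
\end{equation}
The functor $\nu$ is a lift of a boundary Dehn twist \cite{LOT11}. So if $M$ is a handlebody object, then $\nu M$ is a lift of the same handlebody. Taking $X=M$ in \eqref{eq:serre} shows that $\nu M\cong M[g]$. Define
\[
T=\nu^{-1}[g].
\]
Then $T$ fixes every handlebody object.

Exchanging the $\alpha$- and $\beta$-curves of a diagram and reversing its orientation does not change its bimodule. As in \cite{HL19}, this lets us view the invariant of the Auroux-Zarev diagram $\AZ$ as a bimodule over $\Alg_g$ on both sides. It is $\CFDD(\Id)\boxtimes\Alg_g$, and its inverse is $\CFDD(\Id)\boxtimes\Alg_g^*$ \cite[Section 2]{HL19}. Its lifts $J$ have the following properties.
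\begin{enumerate}[label=(C\arabic*)]
\item\label{C:square} $J$ is an equivalence, it conjugates translation by $h\in H_1(F_g)$ to translation by $-h$, and $J^2\cong T$ up to shift.
\item\label{C:conj} If $B$ is a lift of $Y$ with a dividing set $\Gamma$ on the annulus, then $J'BJ^{-1}$ is a lift of $(Y,\Gamma^\dagger)$. Here $\Gamma^\dagger$ is obtained by exchanging $R_+$ with $R_-$ and rotating by half a turn. For the standard sutures, $\Gamma^\dagger=\Gamma$.
\item\label{C:iota} For a Heegaard splitting as above, $J\colon\Hom(M_0,M_1)\to\Hom(JM_0,JM_1)$ is the conjugation map $\iota\colon\CFa(Y,\spinc)\to\CFa(Y,\overline{\spinc})$.
\end{enumerate}
The first two assertions of \ref{C:square} can be read from the formulas for the bimodule and its inverse. These also show that $J^2\nu$ is a translation. An automorphism of $G_g$ that fixes $\lambda$ and induces $-1$ on $H_1(F_g)$ is an involution. So $J^2\nu$ commutes with all translations, and is therefore a shift. Property \ref{C:conj} is the pairing theorem, since $\AZ$ represents the half twist of the sutures (\cite[Section 4]{LOT11}, \cite[Section 4]{Zar10}). Property \ref{C:iota} is the main theorem of \cite{HL19}.

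\begin{definition}
A \emph{reflection} of $\cD_g$ is a lift $J$ of $\AZ$ with $J^2\cong T$. For $g=0$ it is the identity.
\end{definition}

A lift of $\AZ$ that fixes a handlebody object is a reflection. Conversely, if a reflection fixes a handlebody object up to a shift, then the shift is zero. By \eqref{eq:serre}, $J$ fixes $M$ if and only if $\pair{M}{J-}\cong\pair{M}{-}$.

\subsection{Two Hochschild computations}

\begin{lemma}\label{lem:HH}
Let $\Id$ be the identity functor of $\cD_g$, with $g\geq1$.
\begin{enumerate}
\item $\Hom^k(\Id,\Id)=0$ for $k<0$, and $\Hom^0(\Id,\Id)=\FF$.
\item $\Hom^k(\Id,T^{-1})=0$ for $k\neq g$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, we compute with the lift of $\CFDD(\Id)$. A morphism between two of its generators is a pair of strand diagrams with the same support. Such pairs span the diagonal subalgebra of \cite[Section 3]{LOT14}. That algebra lies in non-positive Maslov gradings, and its part in grading zero is spanned by idempotents. So the endomorphism complex vanishes in negative degrees, and a cocycle of degree zero is a function on the generators that is constant along the arrows of $\delta^1$.

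The graph formed by these arrows is connected. Indeed, before lifting, any two idempotents that differ by moving one strand are joined by chords. The chords joining a fixed point to the two points of a matched pair form a loop, whose class in $H_1(F_g)$ is that of the pair. These classes generate $H_1(F_g)$.

For the second part, view $\cD_g$ as modules over the category of graded indecomposable projectives, with one object for each idempotent and each class in $H_1(F_g)$. Then $\Hom(\Id,\nu)$ is dual to the Hochschild complex of this category. A strand diagram that is not an idempotent has nonzero, non-negative support. So the category has no cycles of non-identity basis morphisms, and its normalized Hochschild complex lies in degree zero. Now use $T^{-1}=\nu[-g]$.
\end{proof}

By Lemmas~\ref{lem:handles} and~\ref{lem:HH}, a lift $B$ of a compression body has $\Hom^0(B,B)=\FF$. So an isomorphism between two such lifts is unique up to homotopy, and we suppress it from the notation.

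\section{The two bypass maps}

\begin{proposition}\label{prop:pencil}
For each $g$ there are elements $\eta,\eta'\in\Hom^0(\Id,T)$, equal to the identity if $g=0$, with the following properties:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:comm} For every lift $B$ of a compression body, $TB\cong BT$, $\eta B=B\eta$, and $\eta'B=B\eta'$. In particular, $\eta$ and $\eta'$ are invertible on handlebody objects.
\item\label{P:swap} For every lift $J$ of $\AZ$, $J\eta J^{-1}=\eta'$ and $J\eta'J^{-1}=\eta$.
\item\label{P:free} $\Cone(\eta)\circ\Cone(\eta')=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $g\geq1$, and let $\Gamma_0$ be the standard sutures on the annulus of the identity cobordism. They divide each boundary circle into two intervals $S_+$ and $S_-$. Take an arc that starts on one suture, goes once around the annulus, and ends on the same suture. A disk neighborhood $D$ of this arc meets $\Gamma_0$ in three parallel strands. Rotating these strands inside $D$ gives two more dividing sets:
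\begin{itemize}
\item The image $\Gamma_\tau$ of $\Gamma_0$ under a Dehn twist. Its handedness depends on whether the arc ends above or below its starting point, and we choose it to be that of $T$.
\item A dividing set $\Gamma_+$ consisting of the core circle and two boundary-parallel arcs. One arc cuts off $S_+$ at the top and the other cuts off $S_-$ at the bottom.
\end{itemize}
Let $\Gamma_-=\Gamma_+^\dagger$, which cuts off $S_-$ at the top and $S_+$ at the bottom.

Regard $D$ as a third bordered boundary component. The modules for the three dividing sets on $D$ form an exact triangle \cite[Section 6]{EVZ17}. Since $H_1(D)=0$, this is a triangle of $\ZZ$-graded modules. Tensoring with it and lifting, we obtain an exact triangle, in one of the two cyclic orders, whose terms are $\Id$, a lift $T'$ of $\Gamma_\tau$, and a lift $K$ of $\Gamma_+$.

We use the following vanishing principle. If a suture bounds a disk region, and the region on its other side has further sutures, then the bordered sutured invariant is zero. To see this, take a Heegaard diagram for the manifold without that suture, remove a small disk, and add an attaching circle around the new boundary component. The resulting diagram has no generators.

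Gluing a handlebody to either side of $\Gamma_+$ creates such a suture. So $K$ annihilates every handlebody object, and $T'$ fixes them all. Now $T'$ differs from $T$ by a translation and a shift. No nonzero class in $H_1(F_g)$ dies in every handlebody, so $T'\cong T$. We thus have a map $\Id\to T$ or $T\to\Id$ that is invertible on handlebody objects. The second case is excluded by Lemma~\ref{lem:HH}. Call the map $\eta\colon\Id\to T$. Its cone is $K$.

Next, let $B$ be a lift of a compression body $Y$. If $Y$ is a handlebody, then $\eta B=B\eta$ follows from the vanishing just used. Otherwise, the disk $D$ can be slid along the annulus of $Y$ from one end to the other. By the pairing theorem, $\eta B$ and $B\eta$ are both isomorphic to the lift of the bypass map of $Y$ that has source $B$. Since $B$ has no nontrivial automorphisms, $\eta B=B\eta$. In particular, $\eta$ commutes with translations and with $T$.

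Define $\eta'=J\eta J^{-1}$. This is independent of the lift $J$, because $\eta$ commutes with translations. We have $J\eta'J^{-1}=\eta$, because $\eta$ commutes with $T$. Conjugating the identity $\eta B=B\eta$ and using \ref{C:conj} gives the same identity for $\eta'$.

Finally, \ref{C:conj} shows that $\Cone(\eta')$ is a lift of $\Gamma_-$. When $\Gamma_+$ and $\Gamma_-$ are stacked, in either order, two of the boundary-parallel arcs join to bound a disk region. This proves \ref{P:free}.
\end{proof}

\begin{corollary}\label{cor:vanish}
There is an exact triangle
\begin{equation}\label{eq:koszul}
T^{-1}\longrightarrow\Id\oplus\Id\xrightarrow{(\eta,\eta')}T.
\end{equation}
For every lift $B$ of a compression body, $\Hom^k(B,BT^n)=0$ whenever $k<0$ and $n\geq0$.
\end{corollary}
\begin{proof}
The total cone of the square formed by $\eta$ and $\eta'$ vanishes by \ref{P:free}. Composing the square with $T^{-1}$ gives \eqref{eq:koszul}.

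For the second statement, Lemma~\ref{lem:handles} reduces us to $B=\Id$, and we may assume $g\geq1$. By \ref{P:free}, the map $K\eta'\colon K\to KT$ is an isomorphism. So for every $n\in\ZZ$ there is an exact triangle $T^n\to T^{n+1}\to K$. The case $n=-1$ and Lemma~\ref{lem:HH} give $\Hom^k(\Id,K)=0$ for $k<0$. The result follows by induction on $n\geq0$.
\end{proof}

\section{Construction of the action}

\subsection{A monoidal model for Pin(2)}

\begin{definition}
Let $\cP$ be the following monoidal category. Its objects are the integers. The morphisms from $m$ to $m+2n$ are the monomials $\eta^a\eta'^b$ with $a,b\geq0$ and $a+b=n$, and composition is multiplication. The tensor product adds objects. If $f$ has source $m$, then $f\otimes f'=f\cdot\sigma^m(f')$, where $\sigma$ exchanges $\eta$ and $\eta'$. Let $\cP^{\mathrm{ev}}$ be the full subcategory of even integers.
\end{definition}

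\begin{lemma}\label{lem:model}
The $\infty$-groups obtained from $\cP$ and $\cP^{\mathrm{ev}}$ by inverting all morphisms are $\Pin$ and $S^1$.
\end{lemma}
\begin{proof}
The nerve of $\cP$ is the homotopy quotient of the set $\ZZ$ by the monoid $\mathbb N^2$, acting by bijections. Since $B\mathbb N^2\simeq B\ZZ^2$, it is equivalent to the monoidal groupoid in which $a$ and $b$ are arbitrary integers. Map this groupoid to the fundamental groupoid of $\Pin$, by sending $m$ to $j^m$ and $\eta^a\eta'^b$ to the path $\theta\mapsto e^{i\pi(a-b)\theta}j^m$. This functor is monoidal, and it is a bijection on components and on automorphism groups. The components of $\Pin$ are aspherical, so the result follows.
\end{proof}

Fix a reflection $J$. The invertible functor $J$ gives a monoidal map $m\mapsto J^m$ from $\ZZ$ to the endofunctors of $\cD_g$. By Corollary~\ref{cor:vanish}, the mapping spaces from $J^m$ to $J^{m+2n}$ are discrete for $n\geq0$. So these functors and maps form an ordinary monoidal category, and to extend $m\mapsto J^m$ to $\cP$ we need only check relations up to homotopy.

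Send a morphism $f$ with source $m$ to $fJ^m$. The rule for $\otimes$ holds by \ref{P:swap}. The interchange law gives $\eta T\circ\eta'=T\eta'\circ\eta$, and this equals $\eta'T\circ\eta$ by \ref{P:comm}. So $\eta$ and $\eta'$ commute, and $\cP$ acts on $\cD_g$. The action of $\cP^{\mathrm{ev}}$ involves only $T$, $\eta$, and $\eta'$.

\begin{definition}
Let $\cD_g^\flat\subset\cD_g$ be the full subcategory of objects on which $\eta$ and $\eta'$ are invertible.
\end{definition}

This subcategory is preserved by $J$ and is closed under cones. By Lemma~\ref{lem:model}, the action of $\cP$ on it is an action of $\Pin$. The generator of $\pi_1(S^1)$ acts by the automorphism $u=\eta'^{-1}\eta$ of the identity.

\subsection{Equivariant functors}
In this subsection, \emph{linear} refers either to $\cP^{\mathrm{ev}}$, or to $\cP$ with given reflections $J$ and $J'$ of the source and target. A linear functor restricts to an equivariant functor between the subcategories $\cD^\flat$.

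\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item Suppose that $\Hom^0(B,B)=\FF$ and that $\Hom^k(B,BT^n)=0$ for $k<0$ and $n\geq0$. Then the space of linear structures on $B$ is empty or contractible.
\item A lift $B$ of a compression body is $\cP^{\mathrm{ev}}$-linear. It is $\cP$-linear if $J'B\cong BJ$.
\item Suppose that $B$ and $B'$ are linear, that $\Hom^0(B,B')=\FF$, and that $\Hom^k(B,B'T^n)=0$ for $k<0$ and $n\geq0$. Then the nonzero map $B\to B'$ is linear in an essentially unique way.
\end{enumerate}
\end{lemma}
\begin{proof}
A linear structure consists of isomorphisms $J'^mB\cong BJ^m$ that are natural and multiplicative in $m$, together with higher homotopies. All of these data lie in the mapping spaces from $BJ^m$ to $BJ^{m+2n}$ with $n\geq0$, which are discrete. So a linear structure is the same as a linear structure in the homotopy category.

The isomorphisms are unique if they exist, because $\Hom^0(B,B)=\FF$. Hence they are automatically multiplicative. For a compression body, the hypotheses of the first part hold by Corollary~\ref{cor:vanish}, and naturality is \ref{P:comm}.

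In the third part the mapping spaces are again discrete. The only condition is that the map commute with the isomorphisms above. It does, because there is only one nonzero map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bordered}]
We have proved \ref{B:pin} and \ref{B:comp}. For \ref{B:pair}, a Heegaard splitting of a cobordism factors each lift as $S'S$, where $S$ has only $1$-handles and $S'$ has only $2$-handles. This defines a linear structure on the lift.

Two splittings are related by reparametrizations and stabilizations. Each such move compares the factorizations $(S''S_1)S$ and $S''(S_1S)$ of one composition, in which all the factors and both bracketed terms are lifts of compression bodies. By Lemma~\ref{lem:rigid}, they define equivalent linear structures.

When two cobordisms are glued, the middle of the composition has the form $SS'$. Reordering the handles rewrites it as $S_1'S_1$, and gives a Heegaard splitting of the union. By Lemma~\ref{lem:handles}, $SS'$ satisfies the hypotheses of Lemma~\ref{lem:rigid}(1). So its two linear structures agree.
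\end{proof}

\subsection{Closed three-manifolds}
Let $M_0$ and $M_1$ be handlebody objects representing a rational homology sphere $(Y,\spinc)$. Suppose that $\spinc=\overline{\spinc}$. By \ref{C:iota}, any lift of $\AZ$ takes the pair $(M_0,M_1)$ to a translate of itself, up to shifts. So exactly one lift $J$ fixes both $M_0$ and $M_1$, and it is a reflection.

\begin{definition}
Let $C(Y,\spinc)=\pair{M_0}{M_1}$, graded by the absolute Maslov grading of \cite{OS06}. It is the composition of the linear functors $M_1\colon\cD_0\to\cD_g$ and $\pair{M_0}{-}\colon\cD_g\to\cD_0$. The actions on $\cD_0$ are trivial, so $C(Y,\spinc)$ is a complex with an action of $S^1$, and of $\Pin$ if $\spinc=\overline{\spinc}$.
\end{definition}

\begin{lemma}\label{lem:descend}
Let $S\colon\cD_g\to\cD_h$ be a lift of a compression body with only $1$-handles. Let $M_0,M_1\in\cD_g$ and $M_0'\in\cD_h$ be handlebody objects with $\pair{M_0'}{S-}\cong\pair{M_0}{-}$. If a reflection $J'$ fixes $M_0'$ and $SM_1$, then some reflection $J$ fixes $M_0$ and $M_1$, and
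\[
\pair{M_0'}{SM_1}\simeq\pair{M_0}{M_1}
\]
$\Pin$-equivariantly. The equivalence is $S^1$-equivariant without any assumption about $J'$.
\end{lemma}
\begin{proof}
Choose any lift $J$ of $\AZ$. By \ref{C:conj}, $J'SJ^{-1}$ is a translate of $S$ by a first homology class of the compression body. Since $J'$ fixes $SM_1$, this class comes from $H_1(F_g)$. So after changing $J$ we have $J'S\cong SJ$.

Then $J$ fixes $M_1$, by Lemma~\ref{lem:handles}, and it fixes $\pair{M_0}{-}$. Both complexes are the composition of the three linear functors $M_1$, $S$, and $\pair{M_0'}{-}$. Each of the two partial compositions has only one linear structure, by Lemma~\ref{lem:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}, parts \ref{A:inv} and \ref{A:iota}]
By the Reidemeister-Singer theorem, any two choices of data are related by translations, reparametrizations of the Heegaard surface, and stabilizations. Each of these is a case of Lemma~\ref{lem:descend}. The equivalences preserve the absolute grading, because a nonzero finite-dimensional graded vector space is not isomorphic to a nontrivial shift of itself. Part \ref{A:iota} is \ref{C:iota}.
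\end{proof}

\section{The circle action for the torus}

The goal of this section is Proposition~\ref{prop:rotate}, which says that suitable Dehn filling maps become isomorphisms after inverting $U$.

\begin{convention}
In this section $g=1$, and equivariant means $S^1$-equivariant. We suppress shifts, choosing them so that the named morphisms have degree zero.
\end{convention}

\subsection{Edges and lines}
The indecomposable projectives $P_e\in\cD_1$ are indexed by the edges $e$ of the unit grid in $\RR^2$. Order the four edges at each lattice point as east, north, west, south. Apart from the identities, there is one basis morphism $P_e\to P_{e'}$ for each lattice point at which $e$ precedes $e'$. The consecutive ones are $\rho_1,\rho_2,\rho_3$, and their composites are $\rho_{12},\rho_{23},\rho_{123}$. Morphisms at different lattice points compose to zero. We write type $D$ structures as twisted complexes of edges.

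The lifts of solid tori are the twisted complexes $M_\ell$ obtained by pushing onto the grid a line $\ell$ of rational slope that misses the lattice. Morphisms correspond to intersection points, and compositions count triangles that miss the lattice \cite{Aur10,HKK17,HRW24}. Call a triple of lines or edges \emph{counterclockwise} if their directions are distinct and lie in counterclockwise order in $\RR P^1$. We use the following cases of this dictionary.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L:hom} The complexes $\Hom(P_e,M_\ell)$ and $\Hom(M_\ell,P_e)$ have one-dimensional homology if $\ell$ crosses $e$, and are acyclic otherwise. If $\ell_1$ and $\ell_2$ are not parallel, then $\Hom(M_{\ell_1},M_{\ell_2})$ has one-dimensional homology, with generator $\Theta_{12}$.
\item\label{L:tri} If $(\ell_1,\ell_2,\ell_3)$ is counterclockwise and its triangle, possibly degenerate, contains no lattice point, then $\Theta_{23}\Theta_{12}=\Theta_{13}$.
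\item\label{L:edge} Suppose that $\ell_1$ and $\ell_2$ both cross $e$, and that $(e,\ell_1,\ell_2)$ is counterclockwise and its triangle contains no lattice point. Then $\Theta_{12}$ induces an isomorphism $\Hom(P_e,M_{\ell_1})\simeq\Hom(P_e,M_{\ell_2})$.
\end{enumerate}

The equivariant morphisms between two non-parallel lines therefore form the module $\FF[U]\cdot\Theta_{12}$. For degree reasons, \ref{L:tri} also holds equivariantly.

\subsection{Triangles containing one lattice point}

\begin{proposition}\label{prop:triangle}
If $(\ell_1,\ell_2,\ell_3)$ is counterclockwise and its triangle contains exactly one lattice point, then $\Theta_{23}\Theta_{12}=U\,\Theta_{13}$ as equivariant morphisms.
\end{proposition}

The proof rests on a computation for one triple. Let $\ell_1$ be the line of slope $1$ through $(\frac12,0)$. Let $\ell_2$ be a vertical line just west of the origin, and $\ell_3$ a horizontal line just north of it. Write $M_i=M_{\ell_i}$. Let $v_i$ be the edge going south from $(0,-i)$, and let $h_i$ be the edge going east from $(i,0)$. Then
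\[
M_2=(\cdots\to v_{-1}\to v_0\to v_1\to\cdots),\qquad M_3=(\cdots\to h_1\to h_0\to h_{-1}\to\cdots),
\]
with arrows $\rho_{23}$ and $\rho_{12}$, respectively. The map $\Theta_{23}$ is $\rho_2\colon v_{-1}\to h_{-1}$. Consider the two rays
\[
R=(v_0\to v_1\to\cdots),\qquad R'=(\cdots\to h_1\to h_0).
\]
Write $v=v_0$ and $h=h_0$, and let $\pi\colon R\to P_v$ be the projection. Let $x$ denote both $\rho_{123}\colon P_h\to P_v$ and the map $R'\to R$ that it induces.

In $\Cone(\Theta_{23})$, replace the generator $h_{-1}$ by $h_{-1}+\rho_3v_0$, and replace $h_0$ by $h_0+\rho_1v_{-1}$. This change of basis shows that
\begin{equation}\label{eq:summand}
\Cone(x\colon R'\to R)\text{ is a direct summand of }\Cone(\Theta_{23}).
\end{equation}

Let $r$ and $b$ be the right and bottom edges of the square with top edge $h$ and left edge $v$. Put
\[
E=(h\xrightarrow{\rho_3}r\xrightarrow{\rho_2}b),
\]
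and let $p\colon E\to P_h$ be the projection. Define two maps $s,s'\colon E\to P_v$ by
\[
s=(\rho_1\colon b\to v),\qquad s'=s+xp.
\]
The map $s'$ is homogeneous, because $\gr(\rho_{123})=\lambda^2\gr(\rho_3)\gr(\rho_2)\gr(\rho_1)$.

\begin{lemma}\label{lem:spherical}
If $L$ is the cone of $s$ or of $s'$, then $TL$ is a shift of $L$.
\end{lemma}
\begin{proof}
We compute $\Hom(P_e,L)$. The morphisms at the other three corners of the square cancel in pairs. What remains is one-dimensional for each of the four edges at the origin, and zero for all other edges. The elements $\rho_1,\rho_2,\rho_3$ at the origin act by isomorphisms, so this homology module is generated by the inclusion $P_v\to L$. The same computation for $\Hom(L,P_e)$ shows that $\nu L$ has the same homology module, up to shift.

The edges $r$ and $b$ do not meet the origin. So $\Hom(L,\nu L)$ is the fiber of a map $\Hom(P_v,\nu L)\to\Hom(P_h,\nu L)$ between one-dimensional spaces. This fiber is nonzero by \eqref{eq:serre}, so the map vanishes. Hence some morphism from $L$ to a shift of $\nu L$ is nonzero on $P_v$. It is then an isomorphism on homology.
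\end{proof}

Let $t=\eta+\eta'$. From now on we view $\eta$, $\eta'$, and $t$ as natural maps $T^{-1}X\to X$. The only edges among $r$, $b$, the $v_i$, and the $h_i$ that $\ell_1$ crosses are $v$ and $h$. So $\Hom(M_1,-)$ takes each of $\pi$, $p$, and the inclusion $P_h\to R'$ to an isomorphism. Let $f\colon M_1\to R$ be the nonzero class.

\begin{lemma}\label{lem:factor}
If $y\colon T^{-1}R\to R'$ satisfies $xy=t_R$, then $y\circ T^{-1}f\neq0$.
\end{lemma}
\begin{proof}
Equations \eqref{eq:serre} and \eqref{eq:koszul} give, for each edge $e$, an exact triangle
\[
\Hom(P_e,R)^*[-1]\longrightarrow\Hom(R,P_e)^{\oplus2}\xrightarrow{(\eta,\eta')}\Hom(T^{-1}R,P_e).
\]
The homology of the first two terms is immediate from the definition of $R$, and it determines the third:
\[
\begin{array}{c|c|c|c}
e&\Hom(P_e,R)&\Hom(R,P_e)&\Hom(T^{-1}R,P_e)\\\hline
v&0&\FF\cdot\pi&\FF\cdot\pi\eta\oplus\FF\cdot\pi\eta'\\
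h&\FF&0&\FF\\
r,\ b,\ h_i\ (i\geq1)&0&0&0
\end{array}
\]
The twisted complex $T^{-1}R$ stays within a bounded distance of $R$, so only finitely many edges of $R'$ contribute to $\Hom(T^{-1}R,R')$. By the last row, $y$ comes from a map to $P_h$, and that map lifts to some $z\colon T^{-1}R\to E$. We have
\[
sz+s'z=xpz=\pi t=\pi\eta+\pi\eta'\neq0.
\]
So $z$ spans the one-dimensional homology of $\Hom(T^{-1}R,E)$.

We claim that $sz$ and $s'z$ are both nonzero. If one of them vanished, then the cone $L$ of the corresponding map would have $\dim\Hom^*(T^{-1}R,L)=3$. But by Lemma~\ref{lem:spherical} this dimension equals $\dim\Hom^*(R,L)$, which is $1$ by the middle column of the table.

Thus $sz$ is neither $0$ nor $\pi\eta+\pi\eta'$. So it is $\pi\eta$ or $\pi\eta'$. Both $\eta$ and $\eta'$ are invertible on $M_1$, and $\pi f\neq0$. By naturality, $sz\circ T^{-1}f\neq0$, and hence $z\circ T^{-1}f\neq0$. Finally, $T^{-1}M_1\cong M_1$, and $\Hom(M_1,-)$ takes $E\to P_h\to R'$ to an isomorphism.
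\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
We first treat the triple above. Let $\Phi$ denote the action of the generator of $H_1(S^1)$ on a complex with a circle action. For an object $X$, write $X/t=\Cone(t_X)$. An equivariant structure on $X$ includes a null-homotopy of $1+u_X$, or equivalently of $t_X$. This gives a splitting $X/t\simeq X\oplus T^{-1}X[1]$. If $k\colon X\to X'$ is any morphism between equivariant objects, then $\Phi(k)$ is the off-diagonal component $T^{-1}X[1]\to X'$ of $k/t$. Indeed, both are the loop formed from the two null-homotopies and the naturality square of $u$.

The object $Z=\Cone(\Theta_{23})$ is equivariant. Let $\varphi\colon R\to\Cone(x)\to Z$ be the map given by \eqref{eq:summand}. The composition
\[
R/t\xrightarrow{\varphi/t}Z/t\longrightarrow Z\longrightarrow\Cone(x)
\]
extends the inclusion of $R$. Completing it to a map of exact triangles gives a map $y\colon T^{-1}R\to R'$ with $xy=t_R$. Since $(\varphi f)/t=(\varphi/t)\circ(f/t)$, the image of $\Phi(\varphi f)$ under $Z\to\Cone(x)\to R'[1]$ is $y\circ T^{-1}f$. By Lemma~\ref{lem:factor}, $\Phi$ is nonzero on the homology of $\Hom(M_1,Z)$.

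This homology has dimension at most two, so its equivariant homology is one-dimensional. On the other hand, the equivariant homology is that of the cone of
\[
\Theta_{23}\colon\FF[U]\cdot\Theta_{12}\to\FF[U]\cdot\Theta_{13}.
\]
Hence $\Theta_{23}\Theta_{12}=U\Theta_{13}$. The same argument applies at every lattice point.

For the general case, note that the counterclockwise triples of real lines whose triangle contains just one given lattice point, in its interior, form a connected space. (Shrink the triangle toward the point.) Nearby rational triples are related by moves that rotate one line $\ell_i$ slightly, about a point on its side of the triangle. So it suffices to show that such a move preserves the formula.

Let $\ell_{i'}$ be the line obtained by a small counterclockwise rotation. The thin triangles formed by $\ell_i$, $\ell_{i'}$, and either remaining line contain no lattice points, so \ref{L:tri} applies to them. For $i=2$, it gives
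\[
\Theta_{2'3}\Theta_{12'}=\Theta_{2'3}\Theta_{22'}\Theta_{12}=\Theta_{23}\Theta_{12}.
\]
For $i=1$, composing with $\Theta_{11'}$ takes $\Theta_{1'2}$ to $\Theta_{12}$ and $\Theta_{1'3}$ to $\Theta_{13}$. The case $i=3$ is similar.
\end{proof}

\subsection{Rotating a line}
Call an equivariant map of complexes \emph{local} if it induces an isomorphism on $U^{-1}H_{S^1}$.

Let $N$ be the exterior of a knot in a rational homology sphere, and let $A\colon\cD_1\to\cD_0$ be a lift of $N$. It is equivariant by Theorem~\ref{thm:bordered}, and the complexes $A(M_\ell)$ are the invariants of the Dehn fillings of $N$. Let $\ell_N$ denote the direction of the rational longitude.

We have $A=\pair{N'}{-}$, where $N'$ is a lift of a finitely generated, bounded type $D$ structure. The generators of $N'$ form finitely many orbits under a translation in the direction $\ell_N$. So they lie in a strip parallel to $\ell_N$. In particular, $A(X)=0$ whenever $\Hom(P_e,X)$ is acyclic for all edges $e$ that meet this strip.

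\begin{proposition}\label{prop:rotate}
If $(\ell_N,\ell,\ell')$ is counterclockwise, then $A(\Theta)\colon A(M_\ell)\to A(M_{\ell'})$ is local.
\end{proposition}
\begin{proof}
After a small parallel displacement, we may assume that the point $o=\ell\cap\ell'$ lies on no line through two lattice points. Rotate $\ell$ counterclockwise about $o$ until it reaches $\ell'$. The direction $\ell_N$ does not occur, so the region swept out meets the strip in a bounded set. Let $D$ be a large disk about $o$, containing every edge that meets both the strip and a neighborhood of this set.

The rotating line passes finitely many lattice points of $D$, one at a time. By \ref{L:tri}, we may factor $\Theta$ into steps of two kinds.

In the first kind, the rotation from $\ell_1$ to $\ell_2$ passes no lattice point of $D$. Suppose that an edge $e$ meets the strip and crosses one of the two lines. Its endpoints lie in the two opposite sectors that are not swept out. So it crosses both lines, and $(e,\ell_1,\ell_2)$ is counterclockwise. By \ref{L:hom} and \ref{L:edge}, $A(\Cone(\Theta_{12}))=0$, so $A(\Theta_{12})$ is an isomorphism.

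In the second kind, $\ell_1$ and $\ell_2$ are very close to the line through $o$ and a lattice point $q$, and lie on opposite sides of $q$. Continue the sequence counterclockwise with two more nearby lines $\ell_3$ and $\ell_4$, so that $\ell_1,\dots,\ell_4$ pass alternately on the two sides of $q$. For instance, in affine coordinates with $o=(0,0)$ and $q=(1,0)$, take lines of rational slope close to the graphs of
\[
-\epsilon a,\qquad \epsilon a,\qquad 2\epsilon(a-2),\qquad 3\epsilon a
\]
as functions of $a$. We may assume that $D$ contains all their intersection points, and that $\epsilon$ is small.

The argument for the first kind of step shows that $A(\Theta_{13})$ and $A(\Theta_{24})$ are isomorphisms. The triangles $(\ell_1,\ell_2,\ell_3)$ and $(\ell_2,\ell_3,\ell_4)$ each contain exactly the lattice point $q$. By Proposition~\ref{prop:triangle},
\[
A(\Theta_{23})A(\Theta_{12})=U\,A(\Theta_{13}),\qquad A(\Theta_{34})A(\Theta_{23})=U\,A(\Theta_{24}).
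\]
So $A(\Theta_{23})$ becomes invertible when $U$ is inverted, and hence so does $A(\Theta_{12})$.
\end{proof}

\section{Cobordisms and correction terms}

\subsection{Two-handles and the localization theorem}\label{sec:two}
Let $(H_0,H_1,H_2)$ be a Heegaard triple subordinate to a framed link in $Y=-H_0\cup H_1$, and let $W\colon Y\to Y'$ be the surgery cobordism. If $M_1$ and $M_2$ are lifts of $H_1$ and $H_2$, then $\Hom(M_1,M_2)$ has homology of dimension at most one, by Lemma~\ref{lem:handles}. When it is nonzero, its generator $\Theta$ is the lift of the top generator for $-H_1\cup H_2$.

We use the pairing theorem for triangles (\cite{LOT16}, \cite[Theorem 1.1]{Coh23}): composition with the top generator is the Ozsv\'ath-Szab\'o map of $W$. Triples $(M_0,M_1,M_2)$ with $\Theta\neq0$, up to translation and shifts, index the homotopy classes of triangles modulo doubly periodic domains. So they correspond to the spin$^c$ structures $\mathfrak t$ on $W$ \cite{OS06}, and composition with $\Theta$ is the summand for $\mathfrak t$. The gradings on both sides are defined by Maslov indices of domains. Thus, if $Y$ and $Y'$ are rational homology spheres, this chain map raises the Maslov grading by
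\begin{equation}\label{eq:degree}
\tfrac14\bigl(c_1(\mathfrak t)^2-2\chi(W)-3\sigma(W)\bigr),
\end{equation}
whether or not it is null-homotopic.

\begin{lemma}\label{lem:twohandle}
Let $W\colon Y\to Y'$ be a negative definite cobordism between rational homology spheres, consisting of one $2$-handle. Each spin$^c$ structure $\mathfrak t$ on $W$ gives a local map $C(Y,\mathfrak t|_Y)\to C(Y',\mathfrak t|_{Y'})$. If $\mathfrak t$ is spin, the map is $\Pin$-equivariant and raises the Maslov grading by $1/4$.
\end{lemma}
\begin{proof}
Let $N$ be the exterior of the attaching circle. A Heegaard splitting of $N$ writes its lift as $A=\pair{M_0}{S-}$, where $S$ has only $1$-handles. Take $M_1=SM_\ell$ and $M_2=SM_{\ell'}$, where $\ell$ and $\ell'$ have the two filling slopes. The map in question is $A(\Theta)$.

The sign of the intersection form of $W$ is determined by the cyclic order of $(\ell_N,\ell,\ell')$. To see which order is which, let $N$ be a solid torus and $W=(S^3\times I)\,\#\pm\mathbb{C}P^2$. In the counterclockwise case, some map on $\HFa(S^3)$ is nonzero, by \ref{L:tri}. For $+\mathbb{C}P^2$, the degree \eqref{eq:degree} is never zero. So the counterclockwise case is the negative definite one, and Proposition~\ref{prop:rotate} shows that $A(\Theta)$ is local.

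Now suppose that $\mathfrak t$ is spin, and let $J$ be the reflection fixing $M_0$ and $M_1$. The lifts of $H_2$ that receive a nonzero map from $M_1$ form a $\ZZ$-torsor, up to shift. They correspond to the spin$^c$ structures on $W$ extending $\mathfrak t|_Y$. By \ref{C:square}, $J$ acts on this torsor with linear part $-1$.

Moreover, $J$ preserves the function \eqref{eq:degree}, because $\iota$ preserves absolute gradings. This function is quadratic, with its maximum at $\mathfrak t$. So $J$ fixes $M_2$. By Lemma~\ref{lem:rigid}, the map $M_1\to M_2$ is $\Pin$-equivariant. Its degree is given by \eqref{eq:degree}.
\end{proof}

\begin{lemma}\label{lem:UtoV}
A local, $\Pin$-equivariant map between complexes with finite-dimensional homology induces an isomorphism on $V^{-1}H_{\Pin}$.
\end{lemma}
\begin{proof}
Let $Z$ be the cone. Then $H_{S^1}(Z)$ is finitely generated and $U$-torsion, so it is finite-dimensional. By the spectral sequence $H^*(\ZZ/2;H_{S^1}(Z))\Rightarrow H_{\Pin}(Z)$, the latter is finitely generated over $\FF[Q]$. Since $Q^3=0$, it is finite-dimensional, so $V$ acts nilpotently.
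\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Write $Y$ as the boundary of a four-ball with $2$-handles attached. If $\spinc$ is spin, we may take this four-manifold $X$ to be spin and to induce $\spinc$ \cite{Kap79}. By Rokhlin's theorem, $\sigma(X)/4$ is independent of the choice of $X$ modulo $4$.

The linking matrix is nondegenerate. After handleslides, we may assume that all its leading principal minors are nonzero. Attaching the handles in order then gives a sequence of rational homology spheres from $S^3$ to $Y$. Each elementary cobordism is negative definite, or becomes so when we turn it around and reverse its orientation. Also, $\spinc$ extends over $X$.

So Lemma~\ref{lem:twohandle} connects $C(S^3)=\FF$ to $C(Y,\spinc)$ by a zigzag of local maps. This proves the first statement. In the spin case, Lemma~\ref{lem:UtoV} applies to each map. Each handle changes the grading of the generator by $1/4$ if it is negative definite and by $-1/4$ if it is positive definite. The total change is $-\sigma(X)/4$.
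\end{proof}

\subsection{Duality and ribbon cobordisms}

\begin{proof}[Proof of Theorem~\ref{thm:action}, part \ref{A:dual}]
Write $C(Y)=\pair{M_0}{M_1}$ and $C(-Y)=\pair{M_1}{M_0}$. The same reflection is used for both. Consider the linear endofunctor $B=M_0\otimes\pair{M_0}{-}$ of $\cD_g$. We have $BT\cong B$, and by adjunction $\Hom(B,\Id)\simeq\Hom(M_0,M_0)\simeq\FF$. So the evaluation map $B\to\Id$ is linear, by Lemma~\ref{lem:rigid}. Hence the composition pairing
\begin{equation}\label{eq:pairing}
\pair{M_1}{M_0}\otimes\pair{M_0}{M_1}\longrightarrow\pair{M_1}{M_1}\simeq\FF[-g]
\end{equation}
is equivariant. It is perfect, by \eqref{eq:serre} and the isomorphism $\nu M_1\cong M_1[g]$. It respects the absolute gradings, since $\HFa(-Y)$ is the graded dual of $\HFa(Y)$.
\end{proof}

For the last part we use a theorem of Daemi, Lidman, Vela-Vick, and Wong \cite{DLVW22}. Let $W\colon Y\to Y'$ be a homology cobordism without $3$-handles, and let $\overline W\colon Y'\to Y$ be its reverse. Then $F_{\overline W}\circ F_W$ is the identity of $\HFa(Y)$.

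\begin{proof}[Proof of Theorem~\ref{thm:action}, part \ref{A:ribbon}]
The cobordism has $n$ $1$-handles and $n$ $2$-handles. Choose a Heegaard triple $(H_0,H_1,H_2)$ for the $2$-handles, so that
\[
-H_0\cup H_1=Y\#n(S^1\times S^2),\qquad -H_0\cup H_2=Y'.
\]
After stabilizing, the first splitting is the connected sum of a splitting of $Y$ with $n$ standard splittings of $S^1\times S^2$. Choose lifts $M_0$ and $M_2$, and let $J$ be the reflection fixing them.

Let $K_i\subset H_1(F_g)$ be the kernel of the map to the first homology of the handlebody $H_i$. The lifts $M_1$ with $\pair{M_0}{M_1}\neq0$ form a coset of $(K_0+K_1)/K_1$, which has rank $g-n$. Those with $\Hom(M_1,M_2)\neq0$ form a coset of $(K_1+K_2)/K_1$, which has rank $n$. Since $K_0+K_2=H_1(F_g)$, these two subgroups are complementary. So, up to shift, exactly one lift $M_1$ satisfies both conditions, and $J$ must fix it.

We can write $M_0=SM_0'$ and $M_1=SM_1'$, where $S$ attaches the $n$ standard handles. By Lemmas~\ref{lem:handles} and~\ref{lem:descend}, $\pair{M_0}{M_1}\simeq C(Y)$ equivariantly, up to shift. Also, $\Hom(M_0,M_1)$ has the same homology as $C(Y)$, up to shift.

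Let $\Theta\colon M_1\to M_2$ and $\overline\Theta\colon M_2\to M_1$ be the generators. By Lemma~\ref{lem:rigid}, composition with $\overline\Theta$ is an equivariant map
\[
\psi\colon C(Y')=\pair{M_0}{M_2}\longrightarrow\pair{M_0}{M_1}\simeq C(Y).
\]
By the same lemma, precomposition with $\Theta$ is an equivariant map $\pair{M_2}{M_0}\to\pair{M_1}{M_0}$. Dualizing it and using \eqref{eq:pairing} gives an equivariant map
\[
\phi\colon\pair{M_1}{M_0}^*\longrightarrow C(Y').
\]
By \eqref{eq:serre}, the source of $\phi$ is $\Hom(M_0,M_1)$, and $\phi$ is postcomposition with $\Theta$.

It remains to compare these with the cobordism maps. Up to shifts, there are maps
\[
\pair{M_0}{M_1}\longrightarrow\CFa(Y\#n(S^1\times S^2))\longrightarrow\Hom(M_0,M_1).
\]
The first sums over translations, and the second regards a morphism of the unlifted modules as a periodic morphism of the lifts. Only the lift $M_1$ contributes to compositions with the top generators. So, by Section~\ref{sec:two}, the map of the $2$-handles of $W$ is the second map followed by $\phi$. Similarly, the map of the $2$-handles of $\overline W$ is $\psi$ followed by the first map.

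Hence the identity map $F_{\overline W}F_W$ of $\HFa(Y)$ factors through $(\psi\phi)_*$. The source and target of $(\psi\phi)_*$ have the same dimension as $\HFa(Y)$, so $\psi\phi$ is a quasi-isomorphism. Finally, $F_{\overline W}$ preserves the absolute grading and is $\psi_*$ followed by a homogeneous isomorphism. So $\psi$ preserves the absolute grading as well.
\end{proof}

\subsection{Correction terms}

\begin{definition}\label{def:abc}
Let $Y$ be an integer homology sphere, and let $\Lambda(Y)$ be the image of $H_{\Pin}(C(Y))$ in its localization at $V$. For $i=0,1,2$, let $m_i(Y)$ be the largest Maslov grading of a homogeneous generator $\zeta$ of the localization such that $Q^i\zeta\in\Lambda(Y)$. Set
\[
\gamma(Y)=m_0(Y)/2,\qquad\beta(Y)=m_1(Y)/2,\qquad\alpha(Y)=m_2(Y)/2.
\]
\end{definition}

These numbers are defined by Theorem~\ref{thm:local}, since the Maslov grading on $H_{\Pin}(C(Y))$ is bounded above.

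\begin{proof}[Proof of Theorem~\ref{thm:abc}]
Multiplication by $Q$ preserves $\Lambda(Y)$, so $m_0\leq m_1\leq m_2$. By Theorem~\ref{thm:local}, every homogeneous generator has grading congruent to $-\sigma(X)/4\equiv2\mu(Y)$ modulo $4$. So $\alpha$, $\beta$, and $\gamma$ are integers, and they reduce to $\mu(Y)$.

Next, let $W\colon Y_0\to Y_1$ be a homology cobordism, with handles of index $1$, $2$, and $3$. Slide the $2$-handles so that some of them cancel the $1$-handles homologically. The $1$-handles and these $2$-handles form a homology cobordism without $3$-handles from $Y_0$ to some $Y'$. The remaining handles, turned upside down, form such a cobordism from $Y_1$ to $Y'$.

By \ref{A:ribbon}, $C(Y_0)$ and $C(Y_1)$ are graded retracts of $C(Y')$. All three localizations are free of rank one. So the inclusions and retractions become inverse isomorphisms after localizing, and they identify $\Lambda(Y_0)$, $\Lambda(Y')$, and $\Lambda(Y_1)$. This proves invariance.

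Finally, we prove the duality formulas. The map $B\Pin\to B\mathrm{SU}(2)$ is a bundle with fiber $\RR P^2$, and $H^*(B\mathrm{SU}(2))=\FF[V]$. By \ref{A:dual} and Poincar\'e duality along the fibers, the complexes computing $H_{\Pin}(C(Y))$ and $H_{\Pin}(C(-Y))$ are dual perfect complexes over $\FF[V]$. The duality is given by the coefficient of $Q^2$ in the pairing induced by \eqref{eq:pairing}. So $\Lambda(Y)$ and $\Lambda(-Y)$ are dual $\FF[V]$-lattices.

Choose generators $\zeta$ and $\zeta'$ of the two localizations whose pairing is $1$. Then $Q^iV^k\zeta$ is dual to $Q^{2-i}V^{-k}\zeta'$. Hence $m_{2-i}(-Y)=-m_i(Y)$.
\end{proof}

\begin{example}
The three invariants need not coincide. For $Y=\pm\Sigma(2,3,7)$, the group $\HFa(Y)$ lies in Maslov gradings between $-1$ and $1$, and $\mu(Y)=1$. So $\gamma(Y)$ is odd and $2\gamma(Y)\leq1$, which gives $\gamma(Y)\leq-1$. Applying this to both orientations shows that $\alpha(Y)\geq1$. In particular, $\alpha$, $\beta$, and $\gamma$ all differ from $d(Y)/2=0$.
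\end{example}

\end{document}
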